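\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Cl}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{spr}{Theorem (Stahl, Perevoznikova--Rakhmanov)}
\newtheorem*{st}{Theorem (Stahl)}
\newtheorem*{kp}{Theorem (Karp--Purbhoo)}

\begin{document}

\title[Pointwise convergence of Pad\'e approximants]{Pointwise convergence of Pad\'e approximants to functions with branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Stahl's theorem, the diagonal Pad\'e approximants to a multivalued function with finitely many singular points converge in capacity off a system of arcs of minimal capacity. We prove that the whole sequence converges pointwise, at the rate found by Stahl, outside a set of Hausdorff dimension zero, provided the function has hyper-order zero at its singular points. Nothing else is assumed about the position or the type of these points. In particular, the theorem applies to every multivalued solution, holomorphic at infinity, of a linear differential equation with polynomial coefficients. The growth condition is sharp: for any positive bound on the hyper-order there is a function with two branch points whose approximants are unbounded at each point of an open set.
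\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Consider a series
\[
f(z)=\sum_{k\ge0}c_kz^{-k}
\]
that converges near infinity and is not a rational function. For every $n$ there are polynomials $P_n$ and $Q_n\not\equiv0$ of degree at most $n$ such that
\begin{equation}
\label{pade}
R_n(z):=(Q_nf-P_n)(z)=O\big(z^{-n-1}\big),\qquad z\to\infty.
\end{equation}
The quotient $[n/n]_f:=P_n/Q_n$ is the same for all solutions of \eqref{pade} and is called the $n$-th \emph{diagonal Pad\'e approximant}. Among the convergents of the continued fraction of $f$, it is the last one whose degree does not exceed $n$. We always take for $P_n$ and $Q_n$ the numerator and the denominator of this convergent, up to a common constant factor.

Given a finite set $A\subset\C$, write $f\in\Cl(A)$ if $f$ continues analytically along every path in $\C\setminus A$ that starts near infinity, and the continuation is not single-valued. The approximants are single-valued, so they have to select a system of cuts. The cuts are described by the following result \cite{St85,PR}. A full proof for finite $A$ is in \cite[Section~3]{AY}; see \cite{Kom} for infinite singular sets.

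\begin{spr}
Let $f\in\Cl(A)$. Consider the compact sets whose complement is a domain in which $f$ is meromorphic and single-valued. One of them has the least logarithmic capacity and is contained in all the others of that capacity. Apart from finitely many isolated points of $A$, it is a finite union $\Delta$ of closed analytic arcs. If $g$ is the Green function of $D:=\overline\C\setminus\Delta$ with pole at infinity and $h:=2\partial_zg$, then $h^2$ is a rational function with only simple poles.
\end{spr}

Thus $\Delta$ is an algebraic S-contour in the sense of \cite{Y}. From now on $f$ also denotes the branch that is holomorphic in $D\setminus A$. The main convergence theorem of the subject is the following one \cite{St86,St97}.

\begin{st}
If $f\in\Cl(A)$, then $|f-[n/n]_f|^{1/n}\to e^{-2g}$ in capacity on compact subsets of $\C\setminus\Delta$.
\end{st}

Convergence in capacity yields subsequences that converge almost everywhere. It does not guarantee that the sequence itself converges at a single finite point. The obstacle is the presence of \emph{spurious} poles, which stay in $D$ and may be dense there \cite{St98}.

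The approach to these poles initiated by Nuttall \cite{Nut84} is to find strong asymptotics of $Q_n$ and $R_n$. This was done for polynomial weights by Nuttall and Singh \cite{NS}, on an interval by Nuttall \cite{Nut90}, on disjoint arcs by Suetin \cite{Su}, on three arcs with a common endpoint by Baratchart and Yattselev \cite{BY}, and for semiclassical functions by Mart\'inez-Finkelshtein, Rakhmanov, and Suetin \cite{MRS}. Yattselev \cite{Y} allows any algebraic S-contour, but the jump of $f$ must be a non-vanishing holomorphic function divided by a prescribed square root. Aptekarev and Yattselev \cite{AY} allow algebro-logarithmic branch points, but these must be in generic position and the jump must not vanish inside the arcs. Such formulae leave only boundedly many spurious poles, which is what one needs for pointwise convergence off a small set. They do not cover arbitrary positions of the singular points, jumps with infinitely many zeros, or essential singularities, all of which occur for solutions of linear differential equations.

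For single-valued functions the counterpart of Stahl's theorem is due to Nuttall \cite{Nut70} and Pommerenke \cite{Pom}. In that setting almost everywhere convergence was obtained under growth restrictions by Wallin \cite{Wal} and Edrei \cite{Ed}, and Wallin showed that it may fail for an entire function; see also \cite{Lub}. This suggests asking which growth of a multivalued function allows one to replace convergence in capacity by pointwise convergence.

\begin{definition}
\label{def:growth}
Let $f\in\Cl(A)$ and consider all branches of $f$ in all small sectors with vertex at a point $a\in A$. We say that $f$ has hyper-order at most $\sigma$ if each such branch satisfies, for every $\varepsilon>0$,
\[
\log|f(z)|\le\exp\big\{|z-a|^{-\sigma-\varepsilon}\big\}
\]
for $z$ in the sector close enough to $a$. We say that $f$ has finite order if each branch satisfies $\log|f(z)|\le|z-a|^{-p}$ near $a$ for some $p$.
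\end{definition}

Solutions of linear differential equations with polynomial coefficients (D-finite functions) continue along all paths avoiding the zeros of the leading coefficient, and they have finite order by Gronwall's inequality. They include algebraic and hypergeometric functions and periods.

In this paper we show that the threshold is hyper-order zero. For such $f$, the limit in Stahl's theorem holds pointwise outside a set of Hausdorff dimension zero (Theorem~\ref{thm:main}). For any positive bound on the hyper-order, the approximants can be unbounded at every point of an open set (Theorem~\ref{thm:sharp}). We also bound the number of spurious poles (Theorem~\ref{thm:poles}).

The paper has three further sections. In Section~\ref{sec:contour} we prove a version of Stahl's asymptotics with an explicit error term. As in \cite{St86,GR}, the symmetry of $\Delta$ is the source of the lower bounds, but we use it through analytic continuation of $R_n$ across the arcs. This estimate alone is too weak for the Borel--Cantelli lemma, even for functions of finite order. Section~\ref{sec:clusters} supplies the missing fact: a long run of consecutive denominators can have large clusters of zeros at only a few places. The proof combines a Wronskian of the kind used by Osgood \cite{Os} and Steinmetz \cite{Ste} with a theorem of Karp and Purbhoo \cite{KP} from Schubert calculus. The main results are stated and proved in Section~\ref{sec:main}.

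\section{Estimates Near the Contour}
\label{sec:contour}

Fix $f\in\Cl(A)$. In this section $c$ and $C$ are positive constants that may change from line to line. They may depend on $f$ and on fixed compact sets, but not on $n$ or on the parameter $r$ introduced below. We use the standard facts of potential theory as presented in \cite{Ran}.

\subsection{Natural Parameter}

Let $E$ consist of the points of $A$ on $\Delta$ and the zeros and poles of $h^2$ on $\Delta$. Then $\Delta\setminus E$ is a finite union of open analytic arcs. Near a point $e\in\Delta$ we have $g(z)=\big|\re\int_e^zh\big|$. Hence $h^2$ has order $\iota-2$ at $e$, where $\iota\ge1$ is the number of arcs issuing from $e$.

Label the sides of the arcs by an index $j$, and let $j^*$ be the side opposite to $j$. Along the side $j$, a suitable primitive $\xi$ of $\ii h$ satisfies $\im\xi=g$ and maps the arc onto an interval $(0,\ell_j)$. For small $\delta\in(0,1)$ with $4\delta<\min_j\ell_j$, its inverse $Z_j$ extends holomorphically to the simply connected domain
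\[
\Omega_j:=\big\{\xi:\ \dist(\xi,[0,\ell_j])<2\delta\big\}\setminus\big((-\infty,0]\cup[\ell_j,\infty)\big).
\]
Indeed, near the two ends $Z_j$ is a univalent function of $\xi^{2/\iota}$ or of $(\ell_j-\xi)^{2/\iota}$. We choose $\delta$ so that all of this remains true with $2\delta$ in place of $\delta$. If $\delta$ is small enough, then $Z_{j^*}(\xi)=Z_j(\ell_j-\xi)$ and
\begin{equation}
\label{chart}
g(Z_j(\xi))=|\im\xi|,\qquad \dist(Z_j(\xi),A)\ge c\min\{|\xi|,|\xi-\ell_j|\}^2,\qquad \xi\in\Omega_j.
\end{equation}
The first relation is the S-property of $\Delta$.

For small $t$ the level set $L_t:=\{g=t\}$ is the union of the arcs $Z_j([0,\ell_j]+\ii t)$. Its length is bounded. Since $g$ is H\"older continuous with exponent $1/2$, the distance from $L_t$ to $\Delta\cup L_{2t}$ is at least $ct^2$.

\subsection{Growth Function}

By the monodromy theorem, $f\circ Z_j$ extends from the upper half of $\Omega_j$ to a function $f_j$ holomorphic in $\Omega_j$. The jump
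\[
\rho_j(\xi):=f_j(\xi)-f_{j^*}(\ell_j-\xi)
\]
is holomorphic in $\Omega_j$. It does not vanish identically, since otherwise the arc could be removed from the minimal set.

For small $r>0$, let $M(r)$ be the least number not smaller than $\log(1/r)$ such that
\[
|f(z)|\le e^{M(r)}\quad\text{and}\quad|f_j(\xi)|\le e^{M(r)}
\]
whenever $z\in D$ and $Z_j(\xi)$ are at distance at least $r$ from $A$. Only finitely many branches in finitely many sectors enter this definition. Therefore $M(r)\le r^{-p}$ for some $p$ if $f$ has finite order, and $M(r)\le\exp(r^{-\varepsilon})$ for every $\varepsilon>0$ if $f$ has hyper-order zero, in both cases for small $r$. Set
\begin{equation}
\label{Lambda}
\Lambda=\Lambda(n,r):=\frac{M(r)}r+
\begin{cases}
nr^{1/9}&\text{if $f$ is meromorphic in $D$},\\
n/\log(1/r)&\text{otherwise}.
\end{cases}
\end{equation}

\begin{proposition}
\label{prop:est}
Let $K\subset D\setminus A$ be compact (it may contain infinity) and let $K_0\subset\C\setminus(\Delta\cup A)$ be a closed disc. There are $C$ and $r_0$ with the following property. If $r<r_0$ and $C\Lambda\le n$, then the pair $(P_n,Q_n)$ can be normalized, independently of $K$ and $K_0$, so that each of the functions
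\[
\log|Q_n|-ng\qquad\text{and}\qquad\log|R_n|+ng
\]
is at most $C\Lambda$ on $K$ and has maximum at least $-C\Lambda$ on $K_0$.
\end{proposition}

The proof occupies the next four subsections. Throughout, $M:=M(r)$ and $t:=r^{1/3}$. By \eqref{chart}, for small $r$ the bound $e^M$ holds for $|f|$ on $L_t$ and $L_{2t}$, and for $|f_j(\xi)|$ when $|\xi|,|\xi-\ell_j|\ge t$. The letter $B$ denotes a quantity of the form $C(nt+M)$, where $C$ may grow from line to line. Note that $B\le C\Lambda$.

\subsection{Upper Bounds}

We deal with the singular points in $D$ by the device used in \cite{Pom}. Put
\[
p(z):=\prod_{a\in A\cap D}(z-a)^m,\qquad\mu:=\deg p,\qquad n':=n-\mu.
\]
If $f$ is meromorphic in $D$, we take for $m$ the largest order of its poles there. Otherwise we take $m:=\lceil C_1(n+M)/\log(1/r)\rceil$ with a large constant $C_1$. In both cases $m\le C\Lambda$, so we may assume that $\mu\le n/2$. Write
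\[
Q:=pQ_n,\qquad P:=pP_n,\qquad F:=pR_n=Qf-P,
\]
and normalize by $\max_\Delta|Q|=1$. The functions
\[
v:=\log|Q|-(n+\mu)g\qquad\text{and}\qquad u:=\log|F|+n'g
\]
are subharmonic in $D\setminus A$, including infinity. The Bernstein--Walsh inequality gives $v\le0$. On compact subsets of $D\setminus A$ we have $\log|p|-\mu g=O(m)$, so it is enough to prove the proposition for $u$ and $v$.

Let $\Gamma$ be the union of the circles $|z-a|=r$, $a\in A\cap D$. (If $f$ is meromorphic in $D$, then $F$ is holomorphic there, and we take $\Gamma$ to be empty.) Since $|p|\ge c^m$ on $\Delta$, the Bernstein--Walsh inequality gives $|Q_n|\le e^{Cn}$ on $\Gamma$. Hence $|Qf|\le r^me^{Cn+M}\le1$ on $\Gamma$ if $C_1$ is large. As $F(\infty)=0$ and $P$ is entire,
\[
F(z)=\frac1{2\pi\ii}\oint_{L_t\cup\Gamma}\frac{(Qf)(\zeta)}{z-\zeta}\,\dd\zeta,\qquad z\in L_{2t}.
\]
Thus $|F|\le Ct^{-2}e^{2nt+M}\le e^B$ on $L_{2t}$. The same bound follows for $P=Qf-F$ on $L_{2t}$, and then on $\Delta$ by the maximum principle. Therefore
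\begin{equation}
\label{PQ}
|Q|\le e^{(n+\mu)g}\qquad\text{and}\qquad|P|\le e^{B+(n+\mu)g}\qquad\text{in }\C.
\end{equation}

It follows as before that $|P_n|\le e^{B+Cn}$ on $\Gamma$, so $|F|\le r^me^{C(n+M)}$ there. The constant in this bound does not depend on $C_1$. We fix $C_1$ so large that $u\le0$ on $\Gamma$. The maximum principle gives $u\le B$ in the exterior of $L_{2t}\cup\Gamma$. Inside $L_{2t}$ we use $F=Qf-P$ and \eqref{PQ}. Together these give
\begin{equation}
\label{ubound}
u(z)\le B,\qquad z\in D,\quad\dist(z,A)\ge r.
\end{equation}
This proves the upper bounds in the proposition.

Now continue $F$ across the arcs. Set
\[
F_j:=(Q\circ Z_j)f_j-P\circ Z_j,\qquad U_j(\xi):=\log|F_j(\xi)|+n'\im\xi.
\]
The function $U_j$ is subharmonic in $\Omega_j$ and equals $u\circ Z_j$ in the upper half of $\Omega_j$. In the lower half we apply \eqref{PQ} and the first relation in \eqref{chart}. The result is
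\begin{equation}
\label{Ubound}
U_j(\xi)\le B+2\mu|\im\xi|,\qquad\xi\in\Omega_j,\quad|\xi|,|\xi-\ell_j|\ge t.
\end{equation}

\subsection{Propagation of Smallness}

Let $Y:=C_2\Lambda\le n$ and suppose that $u\le-Y$ on $K_0$ or $v\le-Y$ on $K_0$. We shall reach a contradiction when $C_2$ is large. None of the constants below depends on $C_2$. Recall that $B+\mu\le C\Lambda$.

We claim first that for each $j$ there is a fixed disc in $\Omega_j$ on which $U_j\le-cY$. If $u\le-Y$ on $K_0$, take the disc in the upper half of $\Omega_j$. The claim follows from \eqref{ubound} and the two-constants theorem, applied in a fixed domain relatively compact in $D\setminus A$.

If $v\le-Y$ on $K_0$, take the disc in the lower half of $\Omega_j$. The two-constants theorem gives $v\circ Z_j\le-cY$ on it. There $F_j=F\circ Z_j+(Q\circ Z_j)\rho_j$, so
\[
e^{U_j}\le e^{u-2n'g}+|\rho_j|e^{v+2\mu g},
\]
with $u$, $v$, and $g$ evaluated at $Z_j(\xi)$. Since $2n'\ge n\ge Y$ and $g\ge c$ on the image of the disc, the claim follows again.

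By \eqref{Ubound} and one more application of the two-constants theorem,
\begin{equation}
\label{Usmall}
U_j\le-cY\quad\text{on any fixed compact subset of }\Omega_j.
\end{equation}

\subsection{Endpoints}

Consider the sector $t\le|\xi|\le\delta$, $|\arg\xi|\le3\pi/4$. Its opening exceeds $\pi$, which is the gain provided by the S-property. The subharmonic function $U_j+2\mu\re\xi$ is at most $B$ on the straight sides by \eqref{Ubound}, because $|\im\xi|=-\re\xi$ there. It is at most $B$ on the inner arc, because $\mu t\le nt$. It is at most $-cY$ on the outer arc by \eqref{Usmall}.

The harmonic function
\[
\re\big(\xi^{2/3}-t^{4/3}\xi^{-2/3}\big)
\]
vanishes on the straight sides and on the inner arc, and lies between $0$ and $1$ in the sector. It is at least $t^{2/3}/2$ on $[2t,\delta]$. The maximum principle therefore gives $U_j\le B-cYt^{2/3}$ on $[2t,\delta]$. The same argument applies near $\ell_j$, and \eqref{Usmall} covers the middle of the interval. Hence
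\[
\log|F_j(x)|\le B-cYt^{2/3},\qquad x\in[2t,\ell_j-2t].
\]
Since $Q(Z_j(x))\rho_j(x)=F_j(x)-F_{j^*}(\ell_j-x)$, we obtain
\begin{equation}
\label{Qsmall}
\log|Q(Z_j(x))|\le B-cYt^{2/3}-\log|\rho_j(x)|,\qquad x\in[2t,\ell_j-2t].
\end{equation}

\subsection{Lower Bounds}

The jump may have many zeros, so we estimate it in the mean. In the rectangle $t<\re\xi<\ell_j-t$, $0<\im\xi<\delta$, the function $\log|\rho_j|-M-\log2$ is subharmonic and non-positive. It is at least $-CM$ at a fixed interior point where $\rho_j\neq0$. The harmonic measure of the rectangle at that point has density at least $ct$ on $[2t,\ell_j-2t]$. Consequently,
\begin{equation}
\label{rho}
\int_{2t}^{\ell_j-2t}\log^+\frac1{|\rho_j(x)|}\,\dd x\le\frac{CM}t.
\end{equation}

Let $z\in L_t$, say $z=Z_j(x_0+\ii t)$ with $x_0\in[0,\ell_j]$. Choose an interval $I\subset[2t,\ell_j-2t]\cap[x_0-3t,x_0+3t]$ of length $t$. The function $v\circ Z_j$ is subharmonic and non-positive in the upper half-disc of radius $4t$ centered at $x_0$, and it is upper semicontinuous up to the boundary. The harmonic measure of this half-disc at $x_0+\ii t$ has density at least $c/t$ on $I$. So \eqref{Qsmall} and \eqref{rho} give
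\[
v(z)\le\frac ct\int_I\log|Q(Z_j(x))|\,\dd x\le C\big(nt+Mt^{-2}\big)-cYt^{2/3}.
\]

On the other hand, $\max_{L_t}|Q|\ge\max_\Delta|Q|=1$, so that $\max_{L_t}v\ge-2nt$. It follows that
\[
Y\le C\big(nt^{1/3}+Mt^{-8/3}\big)\le C\big(nr^{1/9}+M/r\big)\le C\Lambda.
\]
This is impossible for large $C_2$, and Proposition~\ref{prop:est} is proved.\qed

\section{Clusters of Zeros}
\label{sec:clusters}

This section concerns polynomials only and is independent of the previous one.

\subsection{Wronskians}

Let $\varphi_1,\ldots,\varphi_d$ be linearly independent polynomials. For a set $J=\{j_1<\cdots<j_d\}$ of non-negative integers, let $a_J$ be the determinant formed by their coefficients at $z^{j_1},\ldots,z^{j_d}$. The numbers $j_i-(i-1)$ are the parts of a partition $\lambda=\lambda(J)$, whose size we denote by $|J|$. Write the Wronskian as
\[
w(z):=\det\left[\frac{\varphi_i^{(l)}(z)}{l!}\right]_{1\le i\le d,\ 0\le l<d}=w_0\prod_{i=1}^\omega(z-z_i).
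\]
By multilinearity,
\begin{equation}
\label{expansion}
w(z)=\sum_Ja_Jv_Jz^{|J|},\qquad v_J:=\det\left[\binom{j_i}l\right]=\frac{\prod_{i<i'}(j_{i'}-j_i)}{\prod_{l<d}l!},
\end{equation}
and each $v_J$ is a positive integer. Let $J_*$ be the set of degrees of the non-zero elements of the span of the $\varphi_i$. Then $|J_*|=\omega$, and $J_*$ alone contributes to the leading term of \eqref{expansion}.

We need to know that there is not much cancellation in \eqref{expansion}. This follows from \cite[Theorem~1.3(v)]{KP}, which builds on the work of Mukhin, Tarasov, and Varchenko \cite{MTV}. Denote by $\chi^\lambda$ the irreducible character of the symmetric group associated with $\lambda$, and by $\mathfrak S_X$ the group of permutations of a set $X$.

\begin{kp}
Consider the operators
\[
\beta^\lambda:=\sum_{\substack{X\subseteq\{1,\ldots,\omega\}\\|X|=|\lambda|}}\ \sum_{\pi\in\mathfrak S_X}\chi^\lambda(\pi)\,\pi\prod_{i\notin X}(-z_i)
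\]
in the irreducible representation of $\mathfrak S_{\{1,\ldots,\omega\}}$ associated with $\lambda(J_*)$. They have a common eigenvector on which the eigenvalues of $\beta^{\lambda(J)}$ are equal, up to a non-zero factor independent of $J$, to the Pl\"ucker coordinates $a_J\,j_1!\cdots j_d!$.
\end{kp}

\begin{lemma}
\label{lem:wr}
For every $J$ and every $s>0$ it holds that $|a_J|s^{|J|}\le|w_0|\prod_{i=1}^\omega(s+|z_i|)$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda(J)$ and let $b_J$ be the eigenvalue of $\beta^\lambda$. By the Frobenius dimension formula,
\[
\epsilon_J:=\frac{\chi^\lambda(1)}{|\lambda|!}=\frac{\prod_{i<i'}(j_{i'}-j_i)}{j_1!\cdots j_d!}.
\]
Hence $a_Jv_J=\varkappa\,\epsilon_Jb_J$ with $\varkappa$ independent of $J$.

The element $\epsilon_J\sum_{\pi\in\mathfrak S_X}\chi^\lambda(\pi)\pi$ is a central idempotent of the group algebra of $\mathfrak S_X$. It acts as an orthogonal projection in any unitary representation. Therefore $\epsilon_J|b_J|$ is at most the coefficient of $s^{|J|}$ in $\prod_i(s+|z_i|)$.

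For $J=J_*$ there is only one set $X$, and the projection is the identity. So $\epsilon_{J_*}b_{J_*}=1$ and $\varkappa=a_{J_*}v_{J_*}=w_0$. It remains to recall that $v_J\ge1$.
\end{proof}

\subsection{Counting Clusters}

Fix $\kappa\ge12$. For a large integer $N$ put
\begin{equation}
\label{params}
L:=\big\lfloor N/\log^3N\big\rfloor,\qquad k:=\big\lfloor N/\log^2N\big\rfloor,\qquad\eta:=(\log N)^{-\kappa}.
\end{equation}
We say that a non-zero polynomial has a \emph{cluster} at $z$ if at least $k$ of its zeros, counted with multiplicity, lie within distance $\eta$ of $z$.

\begin{lemma}
\label{lem:clusters}
Let $S_1$ and $S_2$ be polynomials of degree at most $6N$. Consider the points at which some non-zero polynomial $p_1S_1+p_2S_2$ with $\deg p_1,\deg p_2\le L$ has a cluster. If $N\ge N_0(\kappa)$, then all these points can be covered by $C\log^2N$ discs of radius $2\eta^{1/4}$, where $C$ is an absolute constant.
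\end{lemma}

\begin{proof}
Let $V$ be the space of polynomials $p_1S_1+p_2S_2$ with $\deg p_1,\deg p_2\le2L$. Its dimension $d$ is at most $4L+2$, and its elements have degree less than $7N$. The zeros $z_1,\ldots,z_\omega$ of its Wronskian do not depend on the basis, and $\omega\le7Nd$.

We shall show that at least $kL/2$ of these zeros lie within distance $\eta^{1/4}$ of any point in question. Then a family of such points with mutual distances greater than $2\eta^{1/4}$ has at most $14Nd/(kL)\le C\log^2N$ elements, and a maximal family gives the required covering.

After a translation we may assume that $T=p_1S_1+p_2S_2$, $\deg p_1,\deg p_2\le L$, has a cluster at the origin. Put $s:=\sqrt\eta$ and give $V$ the norm of $L^2$ on the circle $|z|=s$ with respect to normalized arclength. Choose an orthonormal basis $\varphi_1,\ldots,\varphi_d$ whose first $L+1$ elements are polynomial multiples of $T$. This is possible since $z^lT\in V$ for $0\le l\le L$.

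The Cauchy--Binet formula for the Gram determinant reads
\[
\sum_J|a_J|^2s^{2(j_1+\cdots+j_d)}=1.
\]
There are at most $(7N)^d$ non-zero terms, and $j_1+\cdots+j_d\ge|J|$. Hence Lemma~\ref{lem:wr} gives
\begin{equation}
\label{wlow}
|w_0|\prod_{i=1}^\omega(s+|z_i|)\ge(7N)^{-d/2}.
\end{equation}

On the disc $|z|\le2\eta$, every polynomial is bounded by twice its norm. So $|\varphi_i|\le2$ there for all $i$. If $i\le L+1$, then $\varphi_i$ is divisible by a monic polynomial of degree $k$ with zeros in $|z|\le\eta$. This factor is at least $(s/2)^k$ in modulus on $|z|=s$ and at most $(3\eta)^k$ on $|z|\le2\eta$. Thus $|\varphi_i|\le2(6s)^k$ on the latter disc.

For $|z|=\eta$, Parseval's identity on the circle of radius $\eta$ about $z$ shows that the same bounds hold for the Euclidean norms of the vectors $\big(\eta^l\varphi_i^{(l)}(z)/l!\big)_{l<d}$. By Jensen's formula and Hadamard's inequality,
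\begin{equation}
\label{wup}
|w_0|\prod_{i=1}^\omega\max\{\eta,|z_i|\}\le\max_{|z|=\eta}|w|\le2^ds^{-d^2}(6s)^{kL}.
\end{equation}
Since $d^2=o(kL)$ and $d\log N=o(kL)$, dividing \eqref{wlow} by \eqref{wup} yields
\[
\sum_{i=1}^\omega\log\frac{s+|z_i|}{\max\{\eta,|z_i|\}}\ge(1-o(1))\,kL\log\frac1s.
\]

Each term on the left is at most $\log(2/s)$. The terms with $|z_i|>\eta^{1/4}$ are at most $s/|z_i|\le\eta^{1/4}$ each. Their sum is at most $7Nd\log^{-3}N=o(kL)$. Hence at least $(1-o(1))kL$ zeros satisfy $|z_i|\le\eta^{1/4}$, as claimed.
\end{proof}

\section{Main Results}
\label{sec:main}

Recall that $\Delta$ is the S-contour of $f$, that $D$ is its complement, and that $g$ is the Green function of $D$. The growth conditions are those of Definition~\ref{def:growth}.

\begin{theorem}
\label{thm:main}
Let $f\in\Cl(A)$ have hyper-order zero. Then
\begin{equation}
\label{limit}
\lim_{n\to\infty}\big|f(z)-[n/n]_f(z)\big|^{1/n}=e^{-2g(z)}
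\end{equation}
for all $z\in D$ outside a set of Hausdorff dimension zero. Moreover, given $\alpha,\varepsilon>0$, there are discs with radii $r_i$, $\sum r_i^\alpha<\varepsilon$, such that \eqref{limit} holds uniformly on any compact subset of $\C\setminus(\Delta\cup A)$ from which these discs are removed.

In particular, this is true for every multivalued D-finite function holomorphic at infinity.
\end{theorem}

\begin{theorem}
\label{thm:poles}
Let $f\in\Cl(A)$ and let $K\subset D\setminus A$ be compact. Then the number of poles of $[n/n]_f$ in $K$ and the defect $n-\deg Q_n$ are
\begin{itemize}
\item[(a)] $o(n/\log\log n)$ if $f$ has hyper-order zero;
\item[(b)] $O(n/\log n)$ if $f$ has finite order;
\item[(c)] $O(n^\theta)$ for some $\theta<1$ if $f$ has finite order and is meromorphic in $D$.
\end{itemize}
\end{theorem}

The next theorem shows that neither the growth condition in Theorem~\ref{thm:main} nor the bound in (b) can be improved. It concerns functions
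\begin{equation}
\label{example}
f(z)=\frac1{\sqrt{z^2-1}}+H\left(\frac1{z-a}\right),\qquad a>1,\quad H\text{ entire},
\end{equation}
for which $\Delta=[-1,1]$.

\begin{theorem}
\label{thm:sharp}
{\rm(a)} Given $\sigma>0$ and $\tau\ge1$, there is a function \eqref{example} of hyper-order at most $\sigma$, with $a>\tau$, such that
\[
\limsup_{n\to\infty}\big|[n/n]_f(z)\big|=\infty\qquad\text{for all}\quad z\in\{|z|\le\tau\}\setminus[-1,1].
\]

{\rm(b)} Given $\zeta\in\C\setminus[-1,1]$, there are a function \eqref{example} of finite order, with $a>|\zeta|$, and $c>0$ such that $[n/n]_f$ has a pole of multiplicity at least $cn/\log n$ at $\zeta$ for infinitely many $n$.
\end{theorem}

The exceptional set in Theorem~\ref{thm:main} cannot be omitted even for algebraic functions, whose spurious poles may be dense \cite{St98}. We make no claim that the bound in Theorem~\ref{thm:poles}(c) is optimal. In particular, it does not give the boundedness conjectured for algebraic functions; see \cite{AY22}. Infinite singular sets, which Stahl's theorem allows, are not treated here.

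\subsection{Spurious Poles}

We begin with Theorem~\ref{thm:poles}. Choose a domain that contains $K$, a disc $K_0$, and infinity, and is relatively compact in $D\setminus A$. By Proposition~\ref{prop:est}, the function $C\Lambda-\log|Q_n|+ng$ is non-negative and superharmonic in this domain, and it is at most $2C\Lambda$ at some point of $K_0$. The Riesz representation shows that its mass on $K\cup\{\infty\}$ is $O(\Lambda)$. This mass counts the zeros of $Q_n$ in $K$, together with $n-\deg Q_n$ at infinity.

It remains to choose $r=r_n$ in \eqref{Lambda}. If $M(r)\le r^{-p}$, take $r_n=n^{-1/(2p+2)}$. Then $M(r_n)/r_n\le\sqrt n$, and (b) and (c) follow.

If $f$ has hyper-order zero, then for each fixed $b>0$ we have $M(r)/r\le\sqrt n$ when $r=(\log n)^{-b}$ and $n$ is large. Letting $b$ tend to infinity slowly with $n$, we obtain $r_n\to0$ such that
\begin{equation}
\label{smallLambda}
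\Lambda(n,r_n)=o(n/\log\log n).
\end{equation}
This proves (a).\qed

\subsection{Exceptional Discs}

We turn to Theorem~\ref{thm:main}. Normalize $(P_n,Q_n)$ as in Proposition~\ref{prop:est} with $r=r_n$ from \eqref{smallLambda}. Fix $\kappa\ge12$ with $\kappa>24/\alpha$, let $N$ be a large power of $2$, and use the notation \eqref{params}. To estimate $R_n$ from below we introduce the polynomials
\begin{equation}
\label{Tn}
T_n:=Q_nP_{4N}-P_nQ_{4N}=Q_{4N}R_n-Q_nR_{4N},\qquad N\le n\le2N.
\end{equation}
Their degrees are at most $6N$. They are non-zero for large $N$, because $\deg Q_{4N}>2N$ by Theorem~\ref{thm:poles}.

The numerators and the denominators of the convergents of $f$ satisfy one and the same recurrence
\[
y_{l+1}=b_{l+1}y_l+y_{l-1},
\]
where the degree of the polynomial $b_{l+1}$ is the difference of the degrees of the two consecutive denominators.

Split $[N,2N]$ into $O(\log^3N)$ intervals of length at most $L$. Let $S_1$ and $S_2$ be the denominators of the first two convergents that occur as $[n/n]_f$ in one of these intervals, with $S_2=0$ if only one occurs. By the recurrence, every $Q_n$ with $n$ in this interval equals $p_1S_1+p_2S_2$, where $\deg p_1,\deg p_2\le L$. The same $p_1$ and $p_2$ express $P_n$ through the corresponding numerators. So the polynomials $T_n$ have a representation of the same form, and Lemma~\ref{lem:clusters} applies to both families.

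Hence all points at which some $Q_n$ or $T_n$, $N\le n\le2N$, has a cluster are covered by $O(\log^5N)$ discs of radius $2(\log N)^{-\kappa/4}$. Let $X_N$ be the union of these discs and of the $O(N^2)$ discs of radius $N^{-\kappa}$ centered at the zeros of these polynomials. For $N=2^i$, the sum of the $\alpha$-th powers of all the radii is
\[
O\big(i^{5-\alpha\kappa/4}+2^{i(2-\alpha\kappa)}\big),
\]
which is summable in $i$. Thus the discs with $i\ge i_0$ satisfy the condition of the theorem when $i_0$ is large.

It remains to prove that, on compact subsets of $\C\setminus(\Delta\cup A)$,
\begin{equation}
\label{goal}
\log|R_n(z)/Q_n(z)|=-2ng(z)+o(N),\qquad N\le n\le2N,\quad z\notin X_N,
\end{equation}
uniformly in $n$ and $z$. This gives the uniform statement. The first statement follows from it because $\alpha$ and $\varepsilon$ are arbitrary.

\subsection{Pointwise Asymptotics}

It suffices to prove \eqref{goal} on a small closed disc $K_0$. Let $K_1$ and $K_2$ be the concentric discs with twice and three times its radius. We assume that $K_2\subset\C\setminus(\Delta\cup A)$ and that the diameter of $K_2$ is less than $1$. Let $G$ be holomorphic on $K_2$ with $\re G=g$, and put
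\[
\Lambda_N:=\max_{N\le n\le4N}\Lambda(n,r_n)=o(N/\log\log N).
\]
Suppose that $\psi$ is holomorphic on $K_2$ and
\begin{equation}
\label{doubling}
\max_{K_2}|\psi|\le e^{C\Lambda_N},\qquad\max_{K_0}|\psi|\ge e^{-C\Lambda_N}.
\end{equation}
The Poisson--Jensen formula in $K_2$ and Harnack's inequality show that $\psi$ has $O(\Lambda_N)$ zeros $\zeta_l$ in $K_1$ and that
\begin{equation}
\label{minmod}
\log|\psi(z)|\ge\sum_l\log|z-\zeta_l|-O(\Lambda_N),\qquad z\in K_0.
\end{equation}
Integrating \eqref{minmod} over $K_0$, we see that the mean of $\log|\psi|$ there is $O(\Lambda_N)$. So a product of two such functions again satisfies \eqref{doubling}, with a larger constant.

By Proposition~\ref{prop:est}, the functions $Q_ne^{-nG}$ and $R_ne^{nG}$ satisfy \eqref{doubling} for $N\le n\le4N$. For $n\le2N$, formula \eqref{Tn} gives
\begin{equation}
\label{Tsplit}
T_ne^{-(4N-n)G}=\big(Q_{4N}e^{-4NG}\big)\big(R_ne^{nG}\big)+O\big(e^{-cN}\big)\quad\text{on }K_2.
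\end{equation}
Thus the left-hand side satisfies \eqref{doubling} as well.

Now let $\psi$ be $Q_ne^{-nG}$ or $T_ne^{-(4N-n)G}$ with $N\le n\le2N$, and let $z\in K_0\setminus X_N$. The zeros at distance greater than $\eta$ from $z$ contribute
\[
O\big(\Lambda_N\log(1/\eta)\big)=o(N)
\]
to the sum in \eqref{minmod}. There are fewer than $k$ other zeros, and each is at distance at least $N^{-\kappa}$ from $z$. They contribute $O(k\log N)=o(N)$. Therefore $\log|\psi(z)|=o(N)$.

The first choice of $\psi$ gives $\log|Q_n(z)|=ng(z)+o(N)$. The second choice, together with \eqref{Tsplit} and the upper bound for $Q_{4N}$, gives $\log|R_n(z)|\ge-ng(z)-o(N)$. The opposite inequality is contained in \eqref{doubling}. This proves \eqref{goal} and Theorem~\ref{thm:main}.\qed

\subsection{Prescribing a Pole}

The proof of Theorem~\ref{thm:sharp} follows the plan of Wallin's example \cite{Wal}: widely separated blocks of coefficients of $H$ create poles at prescribed points. Here we construct one block.

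Let $\mu$ now denote the arcsine distribution on $[-1,1]$, so that
\[
f_0(z):=\frac1{\sqrt{z^2-1}}=\int\frac{\dd\mu(x)}{z-x}.
\]
Put $\gamma:=\max\{g(z):|z|=\tau+2\}$ and let $a\ge\tau+3$. Constants $C$ may depend on $a$ and $\tau$. Take integers $k\ge1$ and $n\ge3k$ and a point $\zeta$ with $|\zeta|\le\tau+1$. Let $q$ be the orthonormal polynomial of degree $n-3k$ for the positive measure
\[
\dd\nu(x):=\Pi(x)(x-a)^{4k}\dd\mu(x),\qquad\Pi(z):=(z-\zeta)^k(z-\overline\zeta)^k.
\]
Define
\[
Q(z):=(z-a)^k\Pi(z)q(z),\qquad R(z):=\frac1{(z-a)^{3k}}\int\frac{q(x)\dd\nu(x)}{z-x}.
\]
Then $\deg Q=n$. By orthogonality, $R(z)=O(z^{-n-1})$ and
\begin{equation}
\label{Psi}
\Psi(z):=\frac{R(z)}{Q(z)}=\frac1{(z-a)^{4k}\Pi(z)q^2(z)}\int\frac{q^2(x)\dd\nu(x)}{z-x}.
\end{equation}
Since $q\,\dd\nu=(x-a)^{3k}Q\,\dd\mu$, the function $Qf_0-R$ is rational and has no finite pole other than $a$.

Let $b_l$, $k<l\le4k$, be the coefficient of $(z-a)^{-l}$ in the Laurent series of $\Psi$ at $a$. Let $H_*$ be any polynomial of degree at most $4k$ whose coefficients of order $l>k$ are these $b_l$. Then $H_*(1/(z-a))-\Psi(z)$ has a pole of order at most $k$ at $a$, which is cancelled by the zero of $Q$. Hence
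\begin{equation}
\label{poly}
Q(z)\left(f_0(z)+H_*\left(\frac1{z-a}\right)\right)-R(z)\quad\text{is a polynomial}.
\end{equation}

We need two estimates of $\Psi$. The leading coefficient of $q$ is at least $\nu([-1,1])^{-1/2}\ge e^{-Ck}$, and the zeros of $q$ lie in $[-1,1]$. So $|q|\ge e^{-Ck}(a-2)^n$ on $|z-a|=1$. By \eqref{Psi} and Cauchy's estimates,
\begin{equation}
\label{coeff}
|b_l|\le e^{Ck}(a-2)^{-2n}.
\end{equation}

Next, the polynomial $q(z)(z-\zeta)^k(z-a)^{2k}$ has degree $n$ and norm $1$ in $L^2(\mu)$. Expanding it in Chebyshev polynomials shows that it is bounded by $\sqrt{2n+1}\,e^{ng}$. Its last two factors have modulus at least $1$ on $|z|=\tau+2$. Thus $|q|\le\sqrt{2n+1}\,e^{\gamma n}$ on and inside this circle.

For $z\notin[-1,1]$, the values $1/(z-x)$, $x\in[-1,1]$, fill a compact subset of an open half-plane whose boundary passes through the origin. So the integral in \eqref{Psi} has modulus at least some $c(z)>0$ that depends only on $z$. Therefore
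\begin{equation}
\label{large}
|\Psi(z)|\ge\frac{c(z)e^{-2\gamma n-Ck}}{(2n+1)|z-\zeta|^k},\qquad|z|\le\tau,\quad z\notin[-1,1].
\end{equation}

\subsection{Divergence}

Let $\lambda_i\ge3$, $i\ge i_0$, be integers tending to infinity, and let $|\zeta_i|\le\tau+1$. Starting with some $k_{i_0}$, put
\[
n_i:=\lambda_ik_i,\qquad k_{i+1}:=2n_i.
\]
The construction above with $(n,k,\zeta)=(n_i,k_i,\zeta_i)$ produces a function $\Psi_i$ and coefficients $b_l$ for $k_i<l\le4k_i$. These ranges are disjoint. Set $b_l=0$ for all other $l$, and let $H(w):=\sum b_lw^l$. By \eqref{coeff}, for large $i$,
\begin{equation}
\label{decay}
|b_l|\le(a-2)^{-n_i}\le(a-2)^{-\lambda_il/4},\qquad k_i<l\le4k_i.
\end{equation}
So $H$ is entire.

Define $f$ by \eqref{example}, and define $f_{(i)}$ in the same way with $H$ truncated at degree $4k_i$. Then $f-f_{(i)}=O(z^{-2n_i-1})$ at infinity. Together with \eqref{poly}, this shows that
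\begin{equation}
\label{formula}
[n_i/n_i]_f=f_{(i)}-\Psi_i.
\end{equation}

To prove (a), choose $a$ so large that $\log(a-2)\ge40\gamma/\sigma$. Take $\lambda_i:=\lfloor\log i/(9\gamma)\rfloor$ for $i\ge i_0$, with $i_0$ large, and $k_{i_0}:=1$. Then $\log\log k_i=(1+o(1))\log i$, so \eqref{decay} gives $|b_l|\le(\log l)^{-l/\sigma}$ for large $l$. For large $|w|$, the terms of $H(w)$ with $l\ge\exp\{(2|w|)^\sigma\}$ are bounded by $2^{-l}$. Hence
\[
\log|H(w)|\le C\exp\{(2|w|)^\sigma\}\log|w|,
\]
and $f$ has hyper-order at most $\sigma$.

For every large $m$, the centers $\zeta_i$, $2^m\le i<2^{m+1}$, can be chosen so that the discs $|z-\zeta_i|\le i^{-1/3}$ cover $\{|z|\le\tau\}$, since $O(2^{2m/3})$ such discs suffice. Then each point $z$ with $|z|\le\tau$ lies in infinitely many of these discs. For the corresponding indices,
\[
|z-\zeta_i|^{-k_i}\ge i^{k_i/3}\ge e^{3\gamma n_i}.
\]
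If $z\notin[-1,1]$, then \eqref{large} and $k_i=o(n_i)$ show that $\Psi_i(z)\to\infty$ along these indices. Since $f_{(i)}(z)\to f(z)$, statement (a) follows from \eqref{formula}.

To prove (b), take $\tau:=|\zeta|+1$, $a:=\tau+3$, $\zeta_i:=\zeta$, $k_{i_0}:=21$, and $\lambda_i:=\lceil\log k_i\rceil$. Now \eqref{decay} gives $|b_l|\le l^{-cl}$ for large $l$, so $H$ has finite order. By \eqref{large} and \eqref{formula}, the approximant $[n_i/n_i]_f$ has a pole at $\zeta$ of multiplicity at least $k_i\ge cn_i/\log n_i$. This completes the proof of Theorem~\ref{thm:sharp}.\qed

\end{document}
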